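\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Fibered $3$-Manifolds and Analytic Germs]{On Fibered Hyperbolic $3$-Manifolds and Groups of Analytic Germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

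\begin{document}

\begin{abstract}
We prove that every closed fibered hyperbolic $3$-manifold whose monodromy has only even-pronged singularities has a finite cover whose fundamental group embeds in the group of germs of real analytic diffeomorphisms of the line. The embedding is the holonomy of a Loewner-type equation driven by two self-similar functions on a real tree.
\end{abstract}

\maketitle

\section{Introduction}
The holonomy of a leaf of a holomorphic foliation of codimension one takes values in the group $\Diff(\bC,0)$ of germs of holomorphic diffeomorphisms fixing the origin, and so does the first return map of an Abel equation. For real analytic foliations the same part is played by the subgroup $\cD$ of convergent series $a_1x+a_2x^2+\cdots$ with real coefficients and $a_1>0$. One would like to know which finitely generated groups occur inside these groups. For series tangent to the identity, this is Problem~2 of \cite{brudnyi1}.

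The literature offers few non-solvable examples. Free products of abelian groups arise from a theorem of Cohen \cite{cohen}, see also \cite{brudnyi2}. Closed orientable surface groups were embedded by Cantat, Cerveau, Guirardel and Souto \cite{CCGS}, in answer to a question of Cerveau and Ghys. If divergent series are allowed, Brudnyi \cite{brudnyi3} embeds all finitely generated fully residually free groups. Each of these groups is assembled by splittings over abelian subgroups, and the group of a closed hyperbolic $3$-manifold has no such splitting. It does virtually act faithfully on the line by smooth diffeomorphisms, because it virtually lies in a right-angled Artin group \cite{agol,BKK}. This is of no help for analytic germs: centralizers of non-trivial elements of $\cD$ are abelian, so a right-angled Artin subgroup of $\cD$ is a free product of abelian groups.

Here we ask which hyperbolic $3$-manifold groups \emph{virtually} embed in $\cD$. We settle the question for all fibered manifolds whose invariant foliations are locally orientable, with no condition on the genus, the dilatation or the action on homology.

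\begin{thm}\label{main}
Let $M$ be the mapping torus of a pseudo-Anosov homeomorphism of a closed orientable surface, and assume that every singularity of the invariant foliations has an even number of prongs. Then a subgroup of finite index in $\pi_1(M)$ embeds in $\cD$, and hence in $\Diff(\bC,0)$.
\end{thm}

\begin{rem}
Every pseudo-Anosov map lifts to one satisfying the hypothesis, on the orienting double cover of its foliations. This cover is branched at the odd-pronged singularities, so we do not obtain the conclusion for all closed hyperbolic $3$-manifolds. That question remains open.
\end{rem}

\begin{rem}
Let $T$ be the tree of leaves of one invariant foliation, lifted to the universal cover of the fiber. In a suitable finite cover of $M$ we find two functions $u,v$ on $T$ which are equivariant for affine actions on $\bR$, with multipliers $\chi^p$ and $\chi^q$ for a positive character $\chi$ and integers $p<q$. The embedding is the holonomy of
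\[ dx=-\tfrac1q\,x^{q+1}\,dv-\tfrac{\ep}{p}\,x^{p+1}\,du , \]
twisted by $\chi$. It is faithful for all but countably many real $\ep$.
\end{rem}

\begin{rem}
Several ingredients have a history. The twisted transition matrices of Section~\ref{functions} are those underlying McMullen's Teichm\"uller polynomial \cite{mcmullen}, and H\"older functions attached to secondary eigenvalues appear in \cite{bufetov}. Return maps of Abel equations are used as a source of representations in \cite{brudnyi1,brudnyi2}. When $q=2p$ our equation is the chordal Loewner equation with a driving term of the kind studied in \cite{MR}. The discreteness argument of Section~\ref{symmetries} follows the pattern of Levin's work on symmetries of Julia sets \cite{levin}.
\end{rem}

The paper has two halves. Sections \ref{functions} and \ref{resonance} produce the cover and the functions $u,v$, and Section \ref{holonomy} defines the representation. The second half proves faithfulness by following the holonomy to the boundary of its domain. We show in Section \ref{slits} that this boundary is rough, and in Section \ref{symmetries} that two pieces of it can be matched conformally only in a very restricted way. In Section \ref{trivial} we deduce that an arc of $T$ with trivial holonomy contains a shorter one, and Section \ref{embedding} turns this into a proof of Theorem \ref{main}. An appendix lists the standard facts that we use about pseudo-Anosov maps and their mapping tori.

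\section{Equivariant functions on the leaf space}\label{functions}
Since the singularities are even-pronged, the universal cover $P$ of the fiber is a translation surface, on which $\pi_1(M)$ acts by affine maps. After passing to a finite cover, we may assume that each element $g$ of $\Gamma=\pi_1(M)$ multiplies horizontal vectors by $\mu^{\psi(g)}$ and vertical vectors by $\mu^{-\psi(g)}$. Here $\mu>1$, and $\psi:\Gamma\to\bZ$ is onto. This description persists in further finite covers, with the same $P$ and the same class $\xi_0=(\log\mu)\psi$. Let $T$ be the real tree of vertical leaves of $P$.

\begin{defin}
A {\bf straight arc} is the image in $T$ of a compact horizontal segment containing no singular point. We orient it from left to right. A function $f$ on $T$ has {\bf type} $\xi\in\Hom(\Gamma,\bC)$ if $f\circ g-e^{\xi(g)}f$ is constant for every $g\in\Gamma$.
\end{defin}

The horizontal coordinate has type $\xi_0$, and our first task is to deform it. Complete $\psi$ to a basis $\psi,\psi_1,\dots,\psi_n$ of $\Hom(\Gamma,\bZ)$.

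\begin{prop}\label{family}
There is a holomorphic function $\Lambda$ on a ball about $0\in\bC^n$, real at real points, with $\Lambda(0)=\log\mu$ and the following properties.
\begin{enumerate}
\item The Hessian of $\Lambda$ is positive definite at real points, and $e^\Lambda$ is a simple eigenvalue of a matrix of Laurent polynomials in $e^{y_1},\dots,e^{y_n}$.
\item For each $\xi$ in the hypersurface $V=\{\Lambda(y)\psi+\sum y_j\psi_j\}$ there is a non-constant function $v_\xi$ on $T$ of type $\xi$. The value $v_\xi(x)$ is continuous in $(\xi,x)$ and holomorphic in $\xi$.
\item If $\xi\in V$ is real, then $v_\xi$ is real and strictly increasing on straight arcs. The function $v_{\xi_0}$ is a multiple of the horizontal coordinate, up to an additive constant.
\end{enumerate}
\end{prop}

\begin{proof}
Lift the rectangles of a Markov partition to rectangles $R_j\subset P$. We call $gR_j$ a tile of generation $-\psi(g)$. The tiles of generation $N+1$ cut each tile of generation $N$ into vertical strips. Write $g_eR_{k(e)}$ for those which cut $R_j$, where $e$ runs over the edges $j\to k(e)$ of the transition graph, and put
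\[ L(\xi)_{jk}=\sum_{e:j\to k}e^{\xi(g_e)} . \]
Let $e^{\Lambda(y)}$ be the leading eigenvalue of $L(\sum y_j\psi_j)$. It is simple for small $y$, since $L(0)$ is primitive. As $\psi(g_e)=-1$, the matrix $L(\xi)$ has leading eigenvalue $1$ for $\xi\in V$. Let $(c_j(\xi))$ be a holomorphic eigenvector which is positive for real $\xi$. At $\xi_0$ it is proportional to the vector of widths.

The second derivative of $\Lambda$ at $0$ in a real direction $\theta=\sum\theta_j\psi_j$ is non-negative. It vanishes only if $e\mapsto\theta(g_e)$ is cohomologous to a constant \cite[Proposition 4.12]{PP}. In that case $\theta$ agrees with a multiple of $\psi$ on all closed orbits, so $\theta=0$ by Theorem~\ref{three-manifold}(1). Shrinking the ball gives (1).

Give the tile $gR_j$ the weight $e^{\xi(g)}c_j(\xi)$. A tile of generation $N\geq0$ which meets a fixed compact set has $g=g_0g_{e_1}\cdots g_{e_N}$, with $g_0$ in a finite set. Its weight is therefore $O(\mu^{-N/2})$ if the ball is small. For a horizontal segment $I$, let $m_N(I)$ be the total weight of the tiles of generation $N$ that $I$ crosses completely, after being pushed slightly upwards. By the eigenvector equation, $m_{N+1}(I)-m_N(I)$ involves only a bounded number of tiles at the ends of $I$. Hence $m(I)=\lim m_N(I)$ exists. It is additive, continuous in the endpoints and holomorphic in $\xi$, and $m(gI)=e^{\xi(g)}m(I)$.

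Suppose that $I$ and $I'$ are the horizontal sides of a rectangle. A tile which contributes to only one of $m_N(I)$ and $m_N(I')$ has a horizontal side meeting this rectangle. The number of such tiles is bounded independently of $N$, because horizontal sides have bounded length and each generation has the same finite number of orbits under $\ker\psi$. So $m(I)=m(I')$.

It follows that $m$ is locally, also near a singular point, the increment of a function constant on vertical leaves. As $P$ is simply connected, this function is globally defined up to a constant, and it descends to the required function $v_\xi$ on $T$.
\end{proof}

Once a real $\xi\in V$ is chosen, we write $|J|$ for the increment of $v_\xi$ along a straight arc $J$ and call it the length of $J$.

\begin{lem}\label{holder}
Let $\xi\in V$ be real. Let $f$ be a non-constant continuous function on $T$ which has type $\xi'$ for a subgroup of finite index, where $\Re\xi'=r\xi$. Then there is a constant $C$ such that every straight arc satisfies
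\begin{equation}\label{two-sided}
C^{-1}|J|^r\leq\osc_Jf\leq C|J|^r .
\end{equation}
\end{lem}

\begin{proof}
We work in the subgroup, and choose a rectangle $R$ on whose projection $f$ is not constant. By minimality, there is an $L$ such that each non-singular horizontal segment of flat length at least $L$ crosses a translate of $R$ under $\ker\psi$. Every non-singular horizontal segment can be moved by the group to one which meets a fixed compact set and has flat length between $L$ and a fixed $L'$. For such segments both $|J|$ and $\osc_Jf$ are bounded above and away from zero. The ratio $|J|^{-r}\osc_Jf$ is invariant under the group.
\end{proof}

We shall twice need to magnify a straight arc around an arbitrary point.

\begin{lem}\label{zoom}
Let $t$ be an interior point of a straight arc $J$. There are a straight arc $J^*$ and elements $h_k\in\Gamma$, with $\psi(h_k)\to-\infty$, such that the arcs $h_kJ^*$ lie in $J$ and shrink to $t$, while $h_k^{-1}t$ converges to the midpoint of $J^*$.
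\end{lem}

\begin{proof}
Lift $t$ to a point $\tilde t$ on a horizontal segment over $J$. Choose $h_k$ with $\psi(h_k)\to-\infty$ such that $h_k^{-1}\tilde t$ converges in $P$. A small star-shaped polygon about the limit projects to a finite star in $T$. The long horizontal segments through the points $h_k^{-1}\tilde t$ cross this polygon, and each crossing projects onto an arc joining two tips of the star. Pass to a subsequence for which this arc is constant, and shorten it so that the center of the star is its midpoint.
\end{proof}

\section{Resonances in a finite cover}\label{resonance}
A {\bf fork} is a pair $\ell_1,\ell_2$ of horizontal separatrices which issue from one singular point in the same direction. We identify them with their images in $T$, which are rays meeting only at their common vertex. There are finitely many orbits of forks. This section is devoted to

\begin{prop}\label{pair}
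After replacing $\Gamma$ by a subgroup of finite index, there are a class $\xi\in\Hom(\Gamma,\bR)$, a rational number $r\in(\frac12,1)$, and continuous real functions $v$ and $u$ on $T$ of types $\xi$ and $r\xi$, such that
\begin{enumerate}
\item $v$ is strictly increasing on straight arcs,
\item $u$ satisfies \eqref{two-sided}, and
\item there is no fork on whose two branches $u$ is, near the vertex, the same function of $v$.
\end{enumerate}
\end{prop}

Consider the point $\xi'\in V$ with coordinate $y=\alpha+i\beta$. The function $E=\Lambda-\sum y_j\partial_j\Lambda$ is positive at $0$. So for small $y$ the equation
\[ \Re\Lambda(\alpha+i\beta)=r\Lambda(\alpha/r) \]
has a unique solution $r$ near $1$. In other words, $\Re\xi'=r\xi$ for a unique real point $\xi\in V$ near $\xi_0$. Let $\cN\subset V$ be given by $\beta\neq0$ and $|y|$ small. By Proposition~\ref{family}(1) we have $\frac12<r<1$ on $\cN$. We need a point of $\cN$ at which $r$ and $\Im\xi'/2\pi$ are both rational.

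\begin{lem}\label{submersion}
If $n\geq2$, then $\xi'\mapsto(r,\Im\xi')$ is a submersion on a dense open subset of $\cN$.
\end{lem}

\begin{proof}
The map is real analytic and $\cN$ is connected, so one point suffices. Let $\partial$ be the derivative in a fixed real direction $\beta_0\neq0$. For $\beta=t\beta_0$ we have
\[ \Im\Lambda=t\,\partial\Lambda(\alpha)+O(t^3),\qquad r=1-\frac{t^2}{2}\,\frac{\partial^2\Lambda(\alpha)}{E(\alpha)}+O(t^4). \]
The remaining components of $\Im\xi'$ are those of $\beta$. It is therefore enough to show that $\partial\Lambda$ and $\partial^2\Lambda/E$ have independent differentials somewhere. If not, then
\begin{equation}\label{dependent}
E\;d\partial\Lambda\wedge d\partial^2\Lambda+\partial^2\Lambda\sum_jy_j\;d\partial\Lambda\wedge d\partial_j\Lambda=0 .
\end{equation}

The field $\cK=\bC(e^\Lambda,e^{y_1},\dots,e^{y_n})$ has transcendence degree $n$, and it contains all derivatives of $\Lambda$ of positive order. Since $\Lambda$ is not affine, Theorem~\ref{ax} shows that $\Lambda,y_1,\dots,y_n$ are algebraically independent over $\cK$. Equation \eqref{dependent} is linear in these functions, with coefficients in $\cK$. The coefficient of $\Lambda$ gives $d\partial\Lambda\wedge d\partial^2\Lambda=0$, and the others then give $d\partial\Lambda\wedge d\partial_j\Lambda=0$ for all $j$. This is impossible, because the Hessian is non-degenerate and $n\geq2$.
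\end{proof}

For a fork and a real $\xi\in V$, let $m_\xi:\ell_1\to\ell_2$ be the homeomorphism with $v_\xi\circ m_\xi=v_\xi$. We say that $\xi'\in\cN$ {\bf folds} the fork if $v_{\xi'}\circ m_\xi=v_{\xi'}$, where $\Re\xi'=r\xi$. This is a closed condition on $\xi'$. It suffices to check it near the vertex, since some element of $\Gamma$ preserves both branches and contracts them. We call a point of $T$ {\bf periodic} if its stabilizer is non-trivial.

\begin{lem}\label{fold-periodic}
If $\xi'$ folds a fork, then $m_\xi$ takes periodic points to periodic points.
\end{lem}

\begin{proof}
Let $s\in\ell_1$ be a periodic point other than the vertex. Choose $g$ fixing $s$ and contracting a small arc $J\subset\ell_1$ around $s$ into itself. Apply Lemma~\ref{zoom} at $t=m_\xi(s)$. We may choose integers $N_k$ so that
\[ m_k=h_k^{-1}\circ m_\xi\circ g^{N_k} \]
maps $J$ into $J^*$, with $|m_k(J)|$ bounded away from zero.

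The map $(v_\xi,v_{\xi'})$ embeds $J$ and $J^*$ as graphs in $\bR\times\bC$. On these graphs $m_k$ is induced by an element $\Theta_k$ of the product of the affine groups of $\bR$ and $\bC$. By Lemma~\ref{holder} the $\Theta_k$ lie in a compact set, so we may assume that they converge.

Suppose that they are not eventually constant. Then there are elements $\Theta_k^{-1}\Theta_l\neq1$, arbitrarily close to the identity, which carry a fixed piece of the graph over $J$ into that graph. Their powers accumulate on a non-trivial one-parameter group whose short orbits stay in the graph. If this group acts trivially on $\bR$, it fixes a piece of the graph pointwise, and $v_{\xi'}$ is constant on an arc. Otherwise $v_{\xi'}$ is a smooth function of $v_\xi$ on some arc. Both contradict \eqref{two-sided}, since $r<1$.

Hence $m_k=m_l$ for some $k,l$ with $h_k\neq h_l$, and $h_lh_k^{-1}$ fixes $t$.
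\end{proof}

\begin{lem}\label{cover}
After replacing $\Gamma$ by a subgroup of finite index, we have $n\geq2$, and some point of $\cN$ folds no fork.
\end{lem}

\begin{proof}
Write $m_0=m_{\xi_0}$ for the flat isometry between the branches of a fork. Call the fork \emph{bad} if $m_0$ takes some periodic point $s$, other than the vertex, to a periodic point $t$. This notion does not change in finite covers.

For each orbit of bad forks, choose such points $s,t$, and non-trivial elements $g,g'$ fixing them. Since $s\neq t$, these elements have no common non-trivial power. By Theorem~\ref{three-manifold}(2), we may pass to a normal subgroup of finite index with first Betti number at least $3$, in which the powers of $g$ and of $g'$ have linearly independent classes in real homology. By normality, every bad fork then carries a pair with this property. From now on $\Gamma$, $V$ and $\cN$ refer to this subgroup.

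Suppose that every point of $\cN$ folds some fork. Since there are finitely many orbits of forks and folding is a closed condition, one fork is folded by all $\xi'$ in a connected open set. If $s\in\ell_1$ is periodic, then $m_\xi(s)$ depends continuously on $\xi'$. By Lemma~\ref{fold-periodic} it takes values in a countable set, so it is constant. Periodic points are dense, so $m=m_\xi$ is independent of $\xi'$ on this open set. By analytic continuation, $v_\xi\circ m=v_\xi$ for \emph{every} $\xi\in V$. In particular $m=m_0$, and the fork is bad.

Take the chosen $s,t,g,g'$, and pass to powers so that $g$ and $g'$ preserve the branches near $s$ and $t$, with $\psi(g)=\psi(g')<0$. For a small arc $J$ around $s$ we have $m_0(gJ)=g'm_0(J)$. Comparing lengths gives $\xi(g)=\xi(g')$ for all real $\xi\in V$. These classes span $\Hom(\Gamma,\bR)$, because $\Lambda$ is strictly convex. So $g$ and $g'$ are homologous, which is a contradiction.
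\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
The points of $\cN$ which fold no fork form a non-empty open set. By Lemma~\ref{submersion}, it contains a point $\xi'$ with $r\in\bQ$ and $\Im\xi'\in2\pi\Hom(\Gamma,\bQ)$. Pass to the kernel of the finite order character $e^{i\Im\xi'}$, and put
\[ v=v_\xi,\qquad u=\Re(e^{i\theta}v_{\xi'}) . \]
These functions have the required types. For all but finitely many $\theta$ modulo $2\pi$, the function $u$ is non-constant and satisfies $u\circ m_\xi\neq u$ on every fork. By equivariance the latter holds arbitrarily near the vertex. Finally, (2) is Lemma~\ref{holder}.
\end{proof}

\section{Holonomy along arcs}\label{holonomy}
We fix $\Gamma,\xi,r,u,v$ as in Proposition~\ref{pair} for the rest of the paper. Write $r=p/q$ and $\sigma=1/r-1\in(0,1)$. For a real parameter $\ep$, we consider along arcs of $T$ the equation
\begin{equation}\label{equation}
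dz=r\,z^{-\sigma}\,dv+\ep\,du .
\end{equation}
Since $v$ is piecewise monotone on each arc, this is an ordinary differential equation for $z-\ep u$. We use three coordinates, related by
\[ z=w^r=x^{-p},\qquad w=x^{-q} . \]
For $\ep=0$ the equation reads $dw=dv$.

If we write $z-\ep u=X^{-p}$, then \eqref{equation} becomes
\[ dX=-\tfrac1q\,X^{q+1}(1+\ep uX^p)^{-\sigma}dv,\qquad x=X(1+\ep uX^p)^{-1/p} . \]
These expressions are analytic at $X=0$. So transport from $a$ to $b$ defines an element $H_\ep(a,b)\in\cD$ in the coordinate $x$. Its Taylor coefficients are analytic in $\ep$, and continuous as $a$ and $b$ move along an arc. We have
\begin{equation}\label{expansion}
H_\ep(a,b)(x)=x-\tfrac{\ep}{p}\bigl(u(b)-u(a)\bigr)x^{p+1}+O(x^{p+2}) .
\end{equation}

Let $D_g\in\cD$ be the dilation which multiplies $w$ by $e^{\xi(g)}$. Equation \eqref{equation} is invariant when $v$ is multiplied by $\lambda$ and both $z$ and $u$ by $\lambda^r$. As $T$ is a tree, we obtain
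\begin{equation}\label{cocycle}
H_\ep(b,c)\circ H_\ep(a,b)=H_\ep(a,c),\qquad H_\ep(ga,gb)=D_g\circ H_\ep(a,b)\circ D_g^{-1} .
\end{equation}
It follows that, for any $o\in T$, the formula
\begin{equation}\label{representation}
\rho_\ep(g)=H_\ep(go,o)\circ D_g
\end{equation}
defines a homomorphism $\Gamma\to\cD$.

\begin{defin}
A pair of distinct points $a,b\in T$ is {\bf trivial} if $H_\ep(a,b)=\id$ for all $\ep$.
\end{defin}

By \eqref{expansion} and the case $\ep=0$, a trivial pair satisfies $u(a)=u(b)$ and $v(a)=v(b)$. We will show in Section~\ref{embedding} that there are no trivial pairs.

\section{Slit maps}\label{slits}
In this section and the next we work in the coordinate $w$, along a straight arc $J=[a,b]$ with $v(a)<v(b)$. The parameter $\ep$ is small, and $C$ denotes constants depending only on $u$ and $v$. We write $D(c,d)$ for the disc of center $c$ and radius $d$, and use a superscript $+$ for the upper half of a disc with real center.

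Let $s$ be the length travelled along a trajectory. Put $Z=z-\ep(u-u|_{s=0})$ and $W=Z^{1/r}$. Then $|z-Z|\leq C|\ep|s^r$, and
\begin{equation}\label{W}
\frac{dW}{ds}=\pm\Bigl(\frac Zz\Bigr)^{\sigma},
\end{equation}
where the sign is $+$ if we move up $J$ and $-$ if we move down.

\begin{lem}\label{safe}
Transport up $J$ defines a univalent map $F^+_J$ on $\{|\arg w|<\pi/2\}$, which is real on the real axis. Transport down $J$ defines a univalent map $F^-_J$ on $\{|\arg w-\pi|<\pi/2\}$. They satisfy
\[ |F_J^\pm(w)-w\mp|J||\leq C|\ep|(|w|+|J|) . \]
Moreover, for any $\delta>0$, the map $F=F_J^\pm$ satisfies on $D(\pm\delta,\delta/2)$ the bounds
\begin{equation}\label{distortion}
\Bigl|\frac{F''}{F'}\Bigr|\leq\frac{C|\ep|}{\delta},\qquad\bigl|\log|F'|\bigr|\leq C|\ep|\log\Bigl(2+\frac{|J|}{\delta}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $w$ be the initial point. As long as $|W-w\mp s|\leq(|w|+s)/4$, the modulus of $W$ is comparable to $|w|+s$. Then $Z/z=1+O(\ep)$, and \eqref{W} gives $dW/ds=\pm1+O(\ep)$. So the assumption persists, and the first estimate follows.

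For \eqref{distortion}, cut $J$ into consecutive pieces of lengths $\delta,2\delta,4\delta,\dots$. Trajectories from $D(\pm\delta,\delta/2)$ enter the piece of length $2^k\delta$ inside $D(\pm2^k\delta,\frac232^k\delta)$. By the first estimate and Cauchy's inequalities, transport along that piece has there first derivative $1+O(\ep)$ and second derivative $O(\ep/2^k\delta)$. Now apply the chain rule.
\end{proof}

The trajectories that matter to us pass close to $w=0$. Let $\Sigma$ be the sector $0<\arg w<\pi/r$, which is the upper half-plane of the coordinate $z$. On it $\Im(-z^{-\sigma})>0$ and $|z^{-\sigma}|\leq(\Im z)^{-\sigma}$. So transport down $J$ defines a univalent map
\[ G_J:\Sigma\to\Sigma , \]
which we call the {\bf slit map} of $J$.

\begin{lem}\label{near-translation}
If $0<\arg w<\pi$, then $|G_J(w)-w+|J||\leq C|\ep|^{1/2}(|w|+|J|)$.
\end{lem}

\begin{proof}
Rescale so that $|w|+|J|=1$, and put $d=|\ep|^{1/2}$. The velocity $-rz^{-\sigma}$ of $Z$ lies in a fixed cone of angle $\sigma\pi<\pi$. Between the first and the last moment at which $|Z|\leq d$, the path $Z$ therefore has length $O(d)$. During this period $z=O(d)$, so the speed is at least a constant multiple of $d^{-\sigma}$. Thus the period lasts for a time $O(d^{1/r})$, and $W=O(d^{1/r})$ throughout it. Outside it, \eqref{W} gives $dW/ds=-1+O(|\ep|/d)$. The total error is $O(d)$.
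\end{proof}

We call a real number $e\in(0.1|J|,0.9|J|)$ a {\bf landing point} of $J$.

\begin{lem}\label{landing}
The downward trajectory of a landing point $e$ reaches $0$ at an interior point $t$ of $J$, and $e=(1+O(\ep))(v(b)-v(t))$. The point $t$ is a strictly monotone function of $e$, and we write $e=e_J(t)$. The map $G_J$ extends continuously to all landing points.
\end{lem}

\begin{proof}
Suppose that the trajectory stays positive on the interior of $J$. Then nearby trajectories in the upper half-plane violate Lemma~\ref{near-translation}. The estimate for $e$ follows from Lemma~\ref{safe}, applied from points just above $t$. The difference of two positive solutions $z$ increases as we move down, which gives strict monotonicity.

For continuity, fix a small $\delta$. Points of the upper half-plane sufficiently near $e$ reach the level $v(t)+\delta$ inside $D^+(\delta,\delta/8)$. By Lemma~\ref{near-translation}, they reach the level $v(t)-\delta$ inside $D(-\delta,\delta/4)$. By \eqref{distortion}, the rest of the transport maps this disc to a set of diameter $O((\delta|J|)^{1/2})$.
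\end{proof}

The next lemma expresses the roughness of the boundary values of $G_J$.

\begin{lem}\label{rough}
Let $\ep\neq0$ be sufficiently small. Let $e_k$ be real numbers converging to a landing point of $J$, and let $L_k>0$ tend to $0$. Then the maps $\zeta\mapsto G_J(e_k+L_k\zeta)$ cannot be composed on the left with affine maps so as to converge, on the upper half-plane, to a non-constant affine map.
\end{lem}

\begin{proof}
Suppose that they can, and write $e_k=e_J(t_k)$. For small $\delta$, cut $J$ at the levels $v(t_k)\pm\delta$. Let $F^+$ and $F^-$ be the transports along the upper and lower pieces. By \eqref{distortion}, we can choose $\delta=\delta_k\to0$ so that $\delta|(F^+)'(\delta)|=L_k$.

Rescale the middle piece to $[-1,1]$, and rescale $u$ by $\delta_k^{-r}$. Along a subsequence, the rescaled functions converge, modulo constants, to a function $U$ on $[-1,1]$ which satisfies \eqref{two-sided}. Let $G_U$ be the slit map driven by $U$. After rescaling and affine normalization, we may also assume that $F^\pm$ converge to univalent maps $F^\pm_\infty$ on $D(\pm1,\frac12)$. These satisfy the first bound of \eqref{distortion} with $\delta=1$.

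The composition $G_J\circ F^+$ equals the slit map of the middle piece followed by $F^-$. In the limit, our assumption gives
\[ G_U=(F^-_\infty)^{-1}\circ(\text{affine map})\circ F^+_\infty\quad\text{on }D^+(1,\tfrac18). \]
By Lemma~\ref{near-translation}, the left side is close to $w\mapsto w-2$. So the right side is defined on the full disc $D(1,\frac1{16})$, and extends $G_U$ there with $|G_U''/G_U'|\leq C|\ep|$.

Now suppose that this occurs for a sequence of non-zero parameters $\ep\to0$, possibly with different arcs. We may assume that the corresponding functions $U$ converge, and we denote the limit again by $U$. On the upper half-plane, $\ep^{-1}G_U''/G_U'$ converges to $\theta''$, where
\[ \theta(w)=-\frac1r\int_{-1}^1(w-1+s)^{1-r}\,dU(s) \]
is the first variation of \eqref{equation}, with the integral defined by parts. By Montel's theorem, $\theta$ extends holomorphically across $w=1$.

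The imaginary part of $\theta$ at a real point $1-\tau$ is a non-zero constant times
\[ \int_{-1}^{\tau}(\tau-s)^{-r}\bigl(U(s)-U(-1)\bigr)\,ds . \]
This function is therefore smooth near $\tau=0$. By Abel's inversion formula, so is $U$. This contradicts the lower bound in \eqref{two-sided}.
\end{proof}

\section{Conformal symmetries of slit maps}\label{symmetries}
We fix $\ep\neq0$ small enough for the results of Section~\ref{slits} to hold.

\begin{defin}
Let $J,J'$ be straight arcs and $e$ a landing point of $J$. A {\bf link} from $(J,e)$ to $J'$ is a pair $(A,B)$ of germs of biholomorphisms, at $e$ and at $G_J(e)$ respectively, such that $A$ is real and increasing, $A(e)$ is a landing point of $J'$, and
\[ G_{J'}\circ A=B\circ G_J \]
on a small upper half-disc centered at $e$.
\end{defin}

The group $\Gamma$ produces identities of this form. If $K=[a',b']$ and $J=[a,b]$ are straight arcs with $hK\subset J$, put
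\[ f_h(w)=F^+_{[hb',b]}(e^{\xi(h)}w),\qquad\hat f_h(w)=F^-_{[a,ha']}(e^{\xi(h)}w) . \]
We leave the arcs out of the notation. These maps are compatible with composition. Near the landing point of a point $t$ in the middle half of $K$ they satisfy
\begin{equation}\label{group-link}
G_J\circ f_h=\hat f_h\circ G_K .
\end{equation}
By \eqref{distortion}, $f_h$ and $\hat f_h$ have uniformly bounded distortion on discs about $e_K(t)$ and $G_K(e_K(t))$ whose radii are a fixed fraction of $|K|$. Their derivatives there tend to $0$ as $\xi(h)\to-\infty$.

Our aim is to show that a link intertwines contractions of this kind.

\begin{prop}\label{rigidity}
Let $s$ lie in the middle half of a straight arc $J$, and let $g\neq1$ satisfy $gs=s$ and $gJ\subset J$. Let $(A,B)$ be a link from $(J,e_J(s))$ to $J'=[a',b']$, and write $A(e_J(s))=e_{J'}(t)$. Then there are an arc $K=[a'',b'']\subset J'$ containing $t$ in its interior, an element $g'\neq1$ with $g't=t$ and $g'K\subset K$, and an integer $m\geq1$, such that
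\[ \tilde A\circ f_g^m=f_{g'}\circ\tilde A\quad\text{near }e_J(s),\qquad\text{where }\tilde A=(F^+_{[b'',b']})^{-1}\circ A . \]
\end{prop}

We first prove that links from an arc to itself are discrete.

\begin{lem}\label{discrete}
Let $(A_k,B_k)$ be links from $(J,e)$ to $J$ which are defined on fixed discs about $e$ and $G_J(e)$, and which converge there to the identity. Then $A_k=\id$ for large $k$.
\end{lem}

\begin{proof}
By analytic continuation, the link equation holds on a fixed half-disc. Let $\eta_k\to0$ be a positive bound for $|A_k-\id|$, $|A_k'-1|$ and $|B_k'-1|$ on slightly smaller discs. If $A_k\neq\id$ for infinitely many $k$, choose real points $e_k\to e$ with $d_k=A_k(e_k)-e_k\neq0$. Put $L_k=|d_k|/\sqrt{\eta_k}$, so that $L_k\to0$.

Let $G_k$ be the map $\zeta\mapsto G_J(e_k+L_k\zeta)$, normalized by an affine map so that $G_k(i)=0$ and $G_k'(i)=1$. By Koebe's theorem, a subsequence converges to a univalent map $G_\infty$ on the upper half-plane. In the coordinate $\zeta$, the map $A_k$ is $\zeta\pm\sqrt{\eta_k}+O(\eta_k)$ on compact sets. Differentiating the link equation gives
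\[ \frac{G_k'\bigl(\zeta\pm\sqrt{\eta_k}+O(\eta_k)\bigr)}{G_k'(\zeta)}=1+O(\eta_k) . \]
Subtract $1$ and divide by $\sqrt{\eta_k}$. In the limit we find $G_\infty''=0$, which contradicts Lemma~\ref{rough}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigidity}]
Put $e=e_J(s)$. The maps $f_g$ and $\hat f_g$ have attracting fixed points at $e$ and $G_J(e)$. Apply Lemma~\ref{zoom} to $t\in J'$, and write $t_k=h_k^{-1}t$ and $e_k=e_{J^*}(t_k)$. Then $f_{h_k}(e_k)=A(e)$.

Choose integers $N_k\to\infty$ such that the ratio of $(A\circ f_g^{N_k})'(e)$ to $f_{h_k}'(e_k)$ lies between $f_g'(e)$ and $1$. Define
\[ A_k=f_{h_k}^{-1}\circ A\circ f_g^{N_k},\qquad B_k=\hat f_{h_k}^{-1}\circ B\circ\hat f_g^{N_k} . \]
By bounded distortion, the maps $A_k$ are univalent on a fixed disc $D$ about $e$, with derivatives bounded above and away from zero, and $A_k(e)=e_k$. If $D$ is small enough, then \eqref{group-link} gives, for large $k$,
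\[ \hat f_{h_k}\circ G_{J^*}\circ A_k=B\circ\hat f_g^{N_k}\circ G_J\quad\text{on }D^+ . \]
Differentiate this identity at a fixed point of $D^+$, whose images under the $A_k$ stay in a compact subset of the upper half-plane. We see that $\hat f_{h_k}$ and $B\circ\hat f_g^{N_k}$ have comparable derivatives. Hence the $B_k$ are also univalent on a fixed disc about $G_J(e)$, with derivatives bounded above and away from zero.

The pairs $(A_k,B_k)$ are links from $(J,e)$ to $J^*$, and we may assume that they converge. For large $k$ and $l$, the pair $(A_k^{-1}A_l,B_k^{-1}B_l)$ is then a link from $(J,e)$ to $J$ which is close to the identity on fixed discs. By Lemma~\ref{discrete}, $A_k=A_l$ for all large $k$ and $l$. In particular $e_k=e_l$, so $t_k=t_l$.

Fix a large $k$, and take $l$ so large that $N_l>N_k$ and $h_lJ^*$ is strictly contained in $h_kJ^*$. Put
\[ K=h_kJ^*,\qquad g'=h_lh_k^{-1},\qquad m=N_l-N_k . \]
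Then $g'$ fixes $t$, and the equality $A_k=A_l$ is the asserted identity.
\end{proof}

\section{Trivial arcs}\label{trivial}
We can now shorten a trivial pair.

\begin{prop}\label{shorten}
Let $a,b$ be a trivial pair. For all but finitely many $c$ in the interior of $v([a,b])$, and for every $\delta>0$, the open arc $(a,b)$ contains a trivial pair $s,t$ with $|v(s)-c|<\delta$.
\end{prop}

Write $[a,b]$ as a finite union of straight arcs, and let $c$ avoid the values of $v$ at their endpoints. We may assume that $c=0$. After decreasing $\delta$, the part of $[a,b]$ on which $|v|\leq\delta$ consists of disjoint straight arcs $J_1,\dots,J_N$ of length $2\delta$. These are traversed alternately downwards and upwards. Since $v(a)=v(b)$ and $H_\ep(a,b)=\id$, we can close up $[a,b]$ by identifying its ends, and order the arcs cyclically. We number them so that $J_1$ is traversed downwards.

Going once around, starting at the top of $J_1$, we meet the maps
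\begin{equation}\label{cycle}
G_{J_1},\quad E_1,\quad G_{J_2}^{-1},\quad E_2,\quad G_{J_3},\quad\dots,\quad G_{J_N}^{-1},\quad E_N ,
\end{equation}
where $E_i$ is the transport from $J_i$ to $J_{i+1}$. We write them in the coordinate $\zeta=w-v$, in which they are all the identity when $\ep=0$.

Choose $R$, much larger than $\max_{[a,b]}|v|$, with the following property. For $|\ep|\leq1$, transport between any two points of $[a,b]$ is given by the germ $H_\ep$ on the part of the upper half-plane where $|w|>R/2$.

Along the path defining $E_i$ we have $|v|\geq\delta$. So for small $\ep$, the map $E_i$ is univalent on the rectangle $|\Re\zeta|\leq\delta/2$, $|\Im\zeta|\leq3R$. It is real and increasing if $i$ is even. By Lemma~\ref{near-translation}, we may take $\ep$ so small that each $E_i$ moves the points of this rectangle by less than $\delta/100N$, and that each $G_{J_i}$ does the same on its upper half $Q$.

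\begin{lem}\label{probe}
For every sufficiently small $\ep\neq0$ there are distinct arcs $J,J'$ among the $J_i$, with upper endpoints $b_J,b_{J'}$, a connected open set $\Omega\subset Q$, and a holomorphic map $A$ from $\Omega$ to the upper half-plane, with the following properties.
\begin{enumerate}
\item Near some point of $\Omega$ with $|w|>R/2$, the map $A$ equals $H_\ep(b_J,b_{J'})$.
\item The set $\Omega$ contains an upper half-disc with diameter $I\subset\{|\zeta|<0.45\delta\}$. The map $A$ extends across $I$, and at each $e\in I$ it is the first component of a link from $(J,e)$ to $J'$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $\Omega=\{|\Re\zeta|<\delta/4,\ 0<\Im\zeta<2R\}$ at the top of $J_1$, with base point $iR$. We apply the maps \eqref{cycle} in turn, and shrink $\Omega$ when necessary. We maintain two conditions: $\Omega$ is a connected open neighbourhood of the base point, and its image at the top of at least one $J_i$ contains a half-disc with real center.

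Only the maps $G_{J_j}^{-1}$ can fail to be defined. Let $\Omega'$ be the image of $\Omega$ at the bottom of such an arc $J_j$, and let $O=G_{J_j}(\operatorname{int}Q)$. The image of the base point lies in $O$. If $\Omega'\subset O$, we change nothing.

Otherwise let $\Omega''$ be the component of $\Omega'\cap O$ containing the image of the base point. It has a boundary point $y\in\Omega'\cap\partial O$. The preimages under $G_{J_j}$ of points of $\Omega''$ tending to $y$ accumulate at a point $e\in\partial Q$. All our maps move points very little, so $e$ lies on the real side of $Q$, with $|\zeta|<0.4\delta$. Thus $e$ is a landing point, and $G_{J_j}(e)=y$ by Lemma~\ref{landing}. By continuity, $G_{J_j}$ maps a small half-disc at $e$ into $\Omega'\cap O$. The image is connected and meets $\Omega''$, so it lies in $\Omega''$. We replace $\Omega$ by the preimage of $\Omega''$, and both conditions hold again.

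At the end, the composition of all the maps \eqref{cycle} is defined on $\Omega$. It is the identity near the base point, and hence everywhere on $\Omega$. The maps $E_i$ with $i$ even take half-discs to sets containing half-discs. So after rotating the cycle and replacing $\Omega$ by its image, we may assume that $\Omega$ itself contains a half-disc $D^+$ at the top of $J=J_1$. Let $I$ be its diameter.

We now follow $I$ around the cycle, moving to smaller half-discs as we go. Suppose that the composition up to the bottom of an upward arc $J_j$ has the form $B\circ G_J$ on $D^+$, with $B$ univalent near $G_J(D^+\cup I)$. This is the case for $j=2$. Put $A=G_{J_j}^{-1}\circ B\circ G_J$.

If $\Im A$ does not tend to $0$ at some point $e\in I$, then $B(G_J(e))$ is the image under $G_{J_j}$ of a point of the open upper half-plane. In that case $G_{J_j}^{-1}$ and the next three maps of the cycle are holomorphic at the relevant points. Passing to a small half-disc at $e$, we reach the next upward arc with the same hypothesis.

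This cannot happen for $j=N$, since there $A=E_N^{-1}$ is real. So for some $j$ the function $\Im A$ tends to $0$ along $I$. By Schwarz reflection, $A$ extends to a real map across $I$, and $A'>0$ because $A$ preserves the upper half-plane. We take $J'=J_j$. The map $A$ is a partial composition of \eqref{cycle}, so it is defined on all of $\Omega$ and satisfies (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{shorten}]
Fix a small $\ep\neq0$, apply Lemma~\ref{probe}, and return to the coordinate $w$. Take a thin non-singular rectangle in $P$ which projects onto $J$. Periodic points of the monodromy are dense in it. By Lemma~\ref{landing}, we can choose one whose image $s\in J$ satisfies $e=e_J(s)\in I$. The point $s$ lies in the middle half of $J$. An element $g$ which fixes the chosen point and has $\psi(g)<0$ contracts its horizontal leaf, so $gJ\subset J$.

Let $t,K,g',m$ and $\tilde A$ be given by Proposition~\ref{rigidity}. The identity in that proposition is local at $e$, and we must carry it to $w=\infty$. The map $\tilde A=G_{[b'',b_{J'}]}\circ A$ is defined on all of $\Omega$. The inverse of $f_{g'}$ is the map
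\[ \Phi=e^{-\xi(g')}\,G_{[g'b'',b'']} , \]
which is defined on all of $\Sigma$ and preserves it. On a small half-disc $D^+\subset\Omega$ at $e$, which $f_g$ maps into itself, we have
\[ \tilde A=\Phi\circ\tilde A\circ f_g^m . \]

Let $\Pi$ be the quadrant $0<\arg w<\pi/2$, which contains $\Omega$. By Lemma~\ref{safe}, the maps $f_{g^k}$ are defined on $\Pi$, take values in the upper half-plane, and converge locally uniformly to $e$. Therefore
\[ A^\sharp=\Phi^k\circ\tilde A\circ f_{g^{mk}}\qquad(k\text{ large}) \]
is a well defined holomorphic function on $\Pi$. It satisfies $A^\sharp=\Phi\circ A^\sharp\circ f_g^m$ at those points of $\Pi$ which $f_g^m$ maps into $\Pi$. It equals $\tilde A$ on $D^+$, and hence on the connected set $\Omega$. By Lemma~\ref{probe}(1), it equals $H_\ep(b_J,b'')$ on the part of $\Pi$ where $|w|>R/2$. We conclude that
\[ f_{g'}\circ H_\ep(b_J,b'')=H_\ep(b_J,b'')\circ f_g^m \]
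holds in $\cD$.

By \eqref{cocycle}, as germs we have
\[ f_g=H_\ep(s,b_J)\circ D_g\circ H_\ep(b_J,s),\qquad f_{g'}=H_\ep(t,b'')\circ D_{g'}\circ H_\ep(b'',t) . \]
It follows that
\[ D_{g'}\circ H_\ep(s,t)=H_\ep(s,t)\circ D_g^m . \]
Comparing derivatives gives $D_{g'}=D_g^m$, and this is a positive dilation different from the identity. A germ tangent to the identity which commutes with such a dilation is the identity. So $H_\ep(s,t)=\id$.

The points $s\in J$ and $t\in J'$ are distinct, and they may depend on $\ep$. But both are periodic, and there are only countably many periodic points. Hence a single pair occurs for uncountably many $\ep$. That pair is trivial, because the coefficients of $H_\ep(s,t)$ are analytic in $\ep$.
\end{proof}

\section{Constructing the embedding}\label{embedding}
It remains to rule out trivial pairs, and to choose the parameter.

\begin{lem}\label{none}
There are no trivial pairs.
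\end{lem}

\begin{proof}
A \emph{turning point} of an arc is an interior point at which $v$ changes direction. The arc joining a trivial pair has at least one, since $v$ takes the same value at its ends. Choose a trivial pair $a,b$ whose arc has the least possible number $k$ of turning points.

Suppose that $k\geq2$. Every trivial pair in $[a,b]$ encloses all $k$ turning points. These pairs therefore stay away from the diagonal and form a compact set. Applying Proposition~\ref{shorten} to a shortest one gives a contradiction.

Suppose that $k=1$. Near its turning point, $[a,b]$ runs along the two branches of a fork. By Proposition~\ref{shorten}, for a dense set of values $c$ the two points of $[a,b]$ at which $v=c$ form a trivial pair. The function $u$ takes the same value at these two points. By continuity, $u$ is the same function of $v$ on both branches, contrary to Proposition~\ref{pair}(3).
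\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma\subset\pi_1(M)$ be the subgroup of finite index given by Proposition~\ref{pair}. Choose a point $o\in T$ which is not periodic, and consider the homomorphisms $\rho_\ep:\Gamma\to\cD$ of \eqref{representation}.

Let $g\neq1$. If $\rho_\ep(g)=\id$, then $D_g=\id$ by comparing derivatives, and so $H_\ep(go,o)=\id$. Since $go\neq o$, Lemma~\ref{none} provides a Taylor coefficient of $H_\ep(go,o)-\id$ which is a non-zero analytic function of $\ep$. Thus $g$ lies in the kernel of $\rho_\ep$ for at most countably many $\ep$. As $\Gamma$ is countable, $\rho_\ep$ is injective for all but countably many $\ep$.
\end{proof}

\appendix
\section{Pseudo-Anosov maps and their mapping tori}
We keep the notation of Section~\ref{functions}. A pseudo-Anosov map has a Markov partition with primitive transition matrix, and its periodic points are dense. Its invariant foliations are minimal and have neither closed leaves nor saddle connections \cite{FLP}. The leaf space $T$ is a real tree on which $\ker\psi$ acts freely \cite{MS}. We have used the following consequences.
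\begin{itemize}
\item Every arc of $T$ is a finite union of straight arcs. To see this, project a flat geodesic of $P$ and cover its non-vertical pieces by finitely many rectangles. A horizontal segment ending at a singular point can be pushed off that point without changing its image.
\item The horizontal coordinate changes direction along an arc only at the image of a singular point, and there the arc follows the two branches of a fork.
\item An element with $\psi(g)\neq0$ multiplies the flat metric of $T$ by a factor different from $1$, so it fixes at most one point. Hence the periodic points of $T$ form a countable set. They are dense in every straight arc.
\end{itemize}

\begin{thm}\label{three-manifold}
Let $M$ be the mapping torus of a pseudo-Anosov map of a closed orientable surface.
\begin{enumerate}
\item The closed orbits of the suspension flow span $H_1(M,\bR)$.
\item The group $\pi_1(M)$ is word hyperbolic. Every quasiconvex subgroup has a subgroup of finite index which is a retract of a subgroup of finite index in $\pi_1(M)$.
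\end{enumerate}
\end{thm}

For (1), Fried identifies the interior of the dual of the cone generated by the closed orbits with the open cone on a face of the Thurston norm ball \cite[Expos\'e 14]{FLP}, and the latter contains no line. Part (2) combines Thurston's hyperbolization theorem \cite{otal} with the results of Agol \cite{agol} and Haglund and Wise \cite{HW}.

In a torsion-free hyperbolic group, high powers of finitely many non-trivial elements, no two of which have a common non-trivial power, freely generate a quasiconvex subgroup. So (2) gives a subgroup of finite index in which suitable powers of these elements have linearly independent classes in real homology. This persists in smaller subgroups of finite index. Applied to three elements, it gives first Betti number at least $3$. These are the two statements needed in Lemma~\ref{cover}.

Finally, Lemma~\ref{submersion} relies on the following theorem of Ax.

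\begin{thm}[\cite{ax}]\label{ax}
Let $f_1,\dots,f_k$ be holomorphic functions on a ball in $\bC^n$ which are linearly independent over $\bQ$ modulo constants. Then the transcendence degree of $\bC(f_1,\dots,f_k,e^{f_1},\dots,e^{f_k})$ over $\bC$ is at least $k$ plus the rank of the Jacobian matrix $(\partial_jf_i)$.
\end{thm}

\end{document}
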